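\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}\nc{\fl}{\mathfrak l}
\nc{\fu}{\mathfrak u}\nc{\fn}{\mathfrak n}\nc{\fa}{\mathfrak a}
\nc{\fsl}{\mathfrak{sl}}\nc{\fhg}{\hat{\fg}}
\nc{\CC}{\mathbb C}\nc{\ZZ}{\mathbb Z}
\nc{\CO}{\mathcal O}\nc{\cF}{\mathcal F}\nc{\cB}{\mathcal B}
\nc{\cE}{\mathcal E}\nc{\cM}{\mathcal M}\nc{\cS}{\mathcal S}
\nc{\ol}{\overline}\nc{\vac}{|0\rangle}\nc{\veps}{\varepsilon}
\nc{\ad}{\operatorname{ad}}\nc{\gr}{\operatorname{gr}}
\nc{\str}{\operatorname{str}}\nc{\tr}{\operatorname{tr}}
\nc{\ord}{\operatorname{ord}}\nc{\pr}{\operatorname{pr}}
\nc{\Thm}[1]{Theorem~\ref{#1}}\nc{\Prop}[1]{Proposition~\ref{#1}}
\nc{\Lem}[1]{Lemma~\ref{#1}}\nc{\Cor}[1]{Corollary~\ref{#1}}
\newenvironment{thm}[1]{\label{#1}{\bf Theorem.\ }\em}{\par}
\newenvironment{prop}[1]{\label{#1}{\bf Proposition.\ }\em}{\par}
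\newenvironment{lem}[1]{\label{#1}{\bf Lemma.\ }\em}{\par}
\newenvironment{cor}[1]{\label{#1}{\bf Corollary.\ }\em}{\par}

\begin{document}

\title[Modular invariance and minimal growth]{Modular invariance and minimal growth of modules over affine Lie superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fg$ be a basic classical Lie superalgebra and let $k$ be any non-critical level. We prove that the simple affine vertex superalgebra $V_k(\fg)$ is quasi-lisse if and only if its character is modular. At these levels the irreducible highest weight $V_k(\fg)$-modules are exactly the irreducible highest weight modules of minimal growth. Both theorems rest on an inequality, valid for every vertex superalgebra of CFT type, which says that no module is smaller than the simple vacuum module. This inequality also proves the positivity conjecture of Kac and Wakimoto on branching functions.
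\end{abstract}

\keywords{Affine Lie superalgebra, vertex algebra, modular invariance, growth, associated variety}
\maketitle

\section{Introduction}

Let $\fg$ be a basic classical Lie superalgebra over $\CC$, that is, a simple finite-dimensional Lie superalgebra with reductive even part and with a non-degenerate even supersymmetric invariant bilinear form $(-,-)$. The simple Lie algebras, $\mathfrak{psl}(n|n)$ and $D(2|1,a)$ are included. Let $\fhg$ be the non-twisted affinization of $\fg$, and let $2h^\vee$ be the eigenvalue of the Casimir operator on $\fg$. We fix a level $k\neq-h^\vee$ and write $V^k(\fg)$ for the universal affine vertex superalgebra and $V_k(\fg)$ for its simple quotient.

If $\fg$ is a Lie algebra and $k$ is admissible, then $V_k(\fg)$ has three remarkable properties. Its character is a modular function~\cite{KW1}. It is {\em quasi-lisse}, i.e., its associated variety lies in the nilpotent cone~\cite{A1}. Finally, its irreducible highest weight modules are known: they are the admissible modules of level $k$ whose integral root system is isometric to that of the vacuum module. The last statement was conjectured in~\cite{AM} and proved by Arakawa~\cite{A2}.

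\subsection{}
Gorelik and Kac~\cite{GK2}, continuing~\cite{GS}, extended the notion of admissibility to Kac-Moody superalgebras and proved an analogue of Arakawa's theorem at admissible levels. For superalgebras, however, admissibility does not govern modular invariance: it holds at the boundary admissible levels~\cite{GK1}, \cite{GK2}, and fails already for $V_1(\fsl(m|1))$~\cite{KW3}. On the other hand, there are many non-admissible levels at which $V_k(\fg)$ is quasi-lisse. For Lie algebras they were recently classified in~\cite{ADS}; see also~\cite{SYZ}.

This leaves two questions, which make sense at every level. What property of $V_k(\fg)$ is expressed by modular invariance of its character? And what distinguishes the $V_k(\fg)$-modules among all highest weight modules of level $k$?

\subsection{}
For a graded space $X=\oplus_\nu X_\nu$ we set
$$Z_X(t):=\sum_\nu \dim X_\nu\; e^{-t\nu}\quad (t>0),\qquad \gamma(X):=\liminf_{t\to0}\ t\log Z_X(t),$$
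and call $\gamma(X)$ the {\em growth} of $X$. (The growth in the sense of~\cite{KW1} is $6\gamma/\pi^2$.) The vertex superalgebra $V=V_k(\fg)$ is graded by conformal weight. We say that its character is {\em modular} if, for some $a\in\CC$, the function $\chi(\tau)=\sum_n\dim V_n\,e^{2\pi i(n+a)\tau}$ is such that the functions $\chi(A\tau)$, $A\in SL_2(\ZZ)$, span a finite-dimensional space. Thus the weight is zero, and logarithms are allowed.

Arakawa and Kawasetsu~\cite{AK}, extending Zhu's theorem~\cite{Z}, proved that quasi-lisse vertex algebras have modular characters; see also~\cite{AEL}. Our answer to the first question is the converse for all $V_k(\fg)$.

\subsection{}
\begin{thm}{thm:modular}
For $V=V_k(\fg)$ the following conditions are equivalent:
\begin{itemize}
\item[(a)] $V$ is quasi-lisse;
\item[(b)] the character of $V$ is modular;
\item[(c)] $\limsup_{t\to0}\,e^{-\gamma(V)/t}Z_V(t)>0$.
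\end{itemize}
If they fail, then $e^{-\gamma(V)/t}Z_V(t)=O(t^{1/2})$ as $t\to 0$.
\end{thm}

\subsection{}\label{xgrading}
Let $\fh$ be a Cartan subalgebra of $\fg$. Choose $x\in\fh$ such that $\alpha(x)$ is real and $0<|\alpha(x)|<1$ for all roots $\alpha$ of $\fg$. This gives triangular decompositions of $\fg$ and $\fhg$. We grade an irreducible highest weight $\fhg$-module $L$ of level $k$ by $L_0-x$, placing the highest weight vector in degree zero. If $L$ is {\em ordinary}, i.e., $L_0$ has finite-dimensional eigenspaces, we can also take $x=0$, with the lowest eigenspace in degree zero. The next theorem addresses the second question.

\subsection{}
\begin{thm}{thm:arak}
Let $V=V_k(\fg)$ and let $L$ be an irreducible highest weight $\fhg$-module of level $k$.
\begin{itemize}
\item[(i)] One has $\gamma(L)\geq\gamma(V)$, with equality if $L$ is a $V$-module.
\item[(ii)] Assume that $V$ satisfies the conditions of \Thm{thm:modular}. Then $L$ is a $V$-module if and only if $\gamma(L)=\gamma(V)$.
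\item[(iii)] Let $L$ be ordinary and $x=0$. At every non-critical level, $L$ is a $V$-module if and only if $Z_L(t)/Z_V(t)$ is bounded as $t\to0$.
\end{itemize}
\end{thm}

\subsection{}
Both theorems are deduced from general results on a vertex superalgebra $U$ of CFT type and its simple quotient $V$. These require neither finite generation, nor unitarity, nor modular invariance. We list them together with two further applications:
\begin{itemize}
\item \Thm{thm:min}: one has $Z_V(t)\leq Z_M(t)$ for every positive energy $U$-module $M$ and every $t>0$. Moreover, $t\log Z_V(t)$ has a limit as $t\to 0$, and $Z_V(t)\leq e^{\gamma(V)/t}$ for all $t$.
\item \Thm{thm:gap}: if $U$ is conformal and an irreducible $M$ is not a $V$-module, then $Z_M/Z_V\to\infty$.
\item \Cor{cor:KW}: every non-zero branching function of an integrable module over an affine Lie algebra has positive asymptotic dimension. This was conjectured in~\cite{KW2}, and proved by Xu~\cite{X} under finiteness assumptions on the coset.
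\item \Prop{prop:slmn}: for $m>n\geq1$, $V_k(\fsl(m|n))$ is quasi-lisse exactly at the boundary admissible levels.
\end{itemize}
We do not list the quasi-lisse levels for the other superalgebras, and we do not know whether \Thm{thm:arak} (ii) holds without the assumption on $V$.

\subsubsection{Comment}
The method is to count zeros and poles of determinants of correlation functions. It resembles the Wronskian method of~\cite{MMS}, except that the size of our determinants tends to infinity. For rational $C_2$-cofinite vertex algebras with positive conformal weights, the inequality $\lim Z_M/Z_V\geq1$ is proved in~\cite{DJX} by means of the Verlinde formula. \Thm{thm:gap} is an analogue of the drop of Gelfand-Kirillov dimension in a proper quotient of a prime Noetherian algebra~\cite{BK}. In Section~\ref{sect:Levi} we use the Wakimoto realization of Feigin and Frenkel, see~\cite{Fr}. The idea of relating free fields to a point of the associated variety, or to an irregular singularity, appears in~\cite{BMR} and~\cite{Fe}.

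\subsection{Index of definitions and notation}\
\begin{center}
\begin{tabular}{lcl}
graded space, $E_X(D)$ && \ref{graded}\\
CFT type, $J$, $\pr$, $B$ && \ref{CFT}\\
positive energy module, $H$, $m$, $m^*$ && \ref{posenergy}\\
associated variety $X_V$ && \ref{assvar}\\
minor, weight, domination, $\phi_r$ && \ref{minors}\\
$\fl$, $\fu$, $k'$, $V'$, $\cF$, $\gamma_s$ && \ref{Levi}
\end{tabular}
\end{center}

\section{Graded spaces and vertex superalgebras}

\subsection{Graded spaces}\label{graded}
By a graded space we mean $X=\oplus_{\nu\in\mathbb R_{\geq0}}X_\nu$ such that all $X_{\leq\nu}$ are finite-dimensional. Let $\nu_1\leq\nu_2\leq\ldots$ be the degrees of a homogeneous basis. We set
$$E_X(D):=\nu_1+\ldots+\nu_D,$$
and $E_X(D):=\infty$ if $D>\dim X$.

\subsubsection{}
\begin{lem}{lem:major}
If $D_0\leq\dim X$ and $E_{X'}(D)\leq E_X(D)$ for all $D\leq D_0$, then $\sum_{i\leq D_0}e^{-t\nu_i}\leq Z_{X'}(t)$. In particular, $E_{X'}\leq E_X$ implies $Z_X\leq Z_{X'}$.
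\end{lem}
\begin{proof}
Let $\nu'_i$ be the degrees for $X'$. By convexity, $e^{-t\nu'_i}-e^{-t\nu_i}\geq te^{-t\nu_i}(\nu_i-\nu_i')$. The numbers $e^{-t\nu_i}$ decrease and the partial sums of $\nu_i-\nu'_i$ are non-negative, so the claim follows by summation by parts.
\end{proof}

\subsubsection{}
Consider variables $y_{i,n}$, where $i$ runs through a finite set and $n\geq 1$. A {\em degree function} assigns to them positive real degrees such that $\deg y_{i,n}-n$ is bounded. It turns the span of any set of monomials into a graded space.

\subsubsection{}
\begin{lem}{lem:regrade}
If a set of monomials $\Sigma$ is closed under taking divisors, then $\gamma(\Sigma)$ does not depend on the degree function.
\end{lem}
\begin{proof}
Let $\Sigma_N\subset\Sigma$ consist of the monomials in the variables with $n\geq N$. Then
$$Z_{\Sigma_N}(t)\leq Z_\Sigma(t)\leq Z_{\Sigma_N}(t)\prod_{i,\ n<N}(1-e^{-t\deg y_{i,n}})^{-1},$$
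so $\gamma(\Sigma)=\gamma(\Sigma_N)$. On $\Sigma_N$ the ratio of two degree functions is $1+O(1/N)$.
\end{proof}

Such sets arise as follows. A quotient of a free supercommutative algebra by a homogeneous ideal has a basis consisting of the monomials which are not leading monomials of elements of the ideal. We call them {\em standard}; they are closed under taking divisors.

\subsubsection{}
For $a>0$ we will use the classical asymptotics, as $t\to0$,
\begin{equation}\label{eq:prod}
\prod_{n\geq0}(1-e^{-t(n+a)})^{-1}\sim C_a\,t^{a-\frac12}e^{\frac{\pi^2}{6t}},\qquad
\prod_{n\geq0}(1+e^{-t(n+a)})\sim C'_a\,e^{\frac{\pi^2}{12t}},
\end{equation}
where $C_a,C_a'$ are positive constants.

\subsection{Vertex superalgebras of CFT type}\label{CFT}
We say that a M\"obius vertex superalgebra $U$, with operators $L_{-1},L_0,L_1$, is of {\em CFT type} if $U=\oplus_{n\in\ZZ_{\geq0}}U_n$, $\dim U_n<\infty$, $U_0=\CC\vac$ and $L_1U_1=0$. We call $U$ {\em conformal} if these operators come from a conformal vector. We write $|u|=n$ for $u\in U_n$, and denote by $\pr:U\to\CC$ the projection onto $U_0$.

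By~\cite{Li1}, $U$ has a unique invariant bilinear form with $(\vac,\vac)=1$. Its radical $J$ is the maximal proper graded ideal, and we call $V:=U/J$ the {\em simple quotient} of $U$.

Let $B(u,v):=\pr(u_{(|u|+|v|-1)}v)$ be the coefficient of the highest possible pole of $Y(u,z)v$. This form descends to $V$. Invariance, applied to $(Y(u,1)v,\vac)$, gives
\begin{equation}\label{eq:B}
B(u,v)=\pm(e^{L_1}u,e^{L_1}v),
\end{equation}
where the sign depends only on the degree and the parity of $u$.

\subsection{Positive energy modules}\label{posenergy}
Let $x$ be an even diagonalizable derivation of $U$ which commutes with $L_0,L_{\pm1}$ and has real eigenvalues; $x=0$ is allowed. A vector $u$ is {\em homogeneous} if it is an eigenvector of $L_0$, of the parity, and of $x$; the last eigenvalue is denoted by $x_u$.

A {\em positive energy module} is a $U$-module $M$ which is a graded space with $M_0\neq0$, such that the (even) degree operator $H$ satisfies
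\begin{equation}\label{eq:H}
\zeta^HY(u,z)\zeta^{-H}=\zeta^{|u|-x_u}Y(u,\zeta z)\quad\text{for }\zeta>0.
\end{equation}
The modules in \S\ref{xgrading} are of this kind. We fix vectors $m\in M_0$ and $m^*\in M_0^*$ of the same parity with $\langle m^*,m\rangle=1$.

We use the standard properties of correlation functions, see~\cite{FHL}. The series
$$\langle m^*,Y(u_1,z_1)\ldots Y(u_n,z_n)m\rangle$$
is the expansion of a rational function, which is supersymmetric in the pairs $(u_i,z_i)$. Its poles lie on $z_i=0$ and on $z_i=z_j$. Its expansion along $z_i=z_j$ is given by the operator product, so the pole there has order at most $|u_i|+|u_j|$. If some of the points are much closer to $0$ than the others, the function is the sum over intermediate vectors from a homogeneous basis of $M$.

\subsection{Associated variety}\label{assvar}
The vertex superalgebra $V^k(\fg)$ is conformal and of CFT type. For $V=V_k(\fg)$, the algebra $R_V=V/\sum_{n\geq2}\fg_{(-n)}V$ is a quotient of $S(\fg)$. Its reduced spectrum is the associated variety $X_V$. This is a closed cone in $\fg_{\ol0}^*=\fg_{\ol0}$, stable under the adjoint group. One calls $V$ quasi-lisse if $X_V$ consists of finitely many orbits or, equivalently, of nilpotent elements of $[\fg_{\ol0},\fg_{\ol0}]$. The closure of an orbit contains the semisimple parts of its elements, so
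\begin{equation}\label{eq:ql}
V\text{ is quasi-lisse}\ \Longleftrightarrow\ X_V\cap\fh=\{0\}.
\end{equation}

\section{Minimality of the vacuum module}

In this section $U$ is of CFT type, $V$ is its simple quotient, and $M$ is a positive energy $U$-module.

\subsection{}
\begin{thm}{thm:min}
\begin{itemize}
\item[(i)] One has $Z_V(t)\leq Z_M(t)$ for all $t>0$.
\item[(ii)] One has $Z_V(t)\leq e^{\gamma(V)/t}$ for all $t>0$. In particular, $t\log Z_V(t)$ tends to $\gamma(V)\in[0,\infty]$ as $t\to0$.
\end{itemize}
\end{thm}

The proof occupies \S\S\ref{minors}--\ref{pfmin}.

\subsection{Minors}\label{minors}
Let $\phi$ be a bilinear form on a graded space, with values in a field containing $\CC$. For a vector $p\neq0$ let $|p|$ be the largest degree of a component of $p$. A {\em minor} of size $D$ is a determinant $\det(\phi(p_i,q_j))_{i,j=1}^D$, and its {\em weight} is $\sum_i(|p_i|+|q_i|)$. By multilinearity, a non-zero minor yields a non-zero minor of no greater weight in which all $p_i,q_i$ belong to a prescribed homogeneous basis.

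We say that $\phi$ {\em dominates} a graded space $X$ if, for each $D\leq\dim X$, it has a non-zero minor of size $D$ and of weight at most $2E_X(D)$.

For $r\geq1$ define a form $\phi_r$ on $U^{\otimes r}$, with values in rational functions, by
$$\phi_r(\otimes u_i,\otimes v_i):=\langle m^*,Y(u_1,w_1)\ldots Y(u_r,w_r)\,Y(v_1,z_1)\ldots Y(v_r,z_r)m\rangle .$$
For $r=1$ we write $w,z$ instead of $w_1,z_1$.

\subsubsection{}
\begin{lem}{lem:count}
A non-zero minor of $\phi_r$ of size $D$ has weight at least $\frac2rE_M(D)$.
\end{lem}
\begin{proof}
We may assume that the rows $u$ and the columns $v$ are tensor products of homogeneous vectors. Fix generic numbers $w_i,z_i$, and let $\Delta(\zeta)$ be the value of the minor at the points $w_i,\zeta z_i$. This is a non-zero rational function of $\zeta$.

Its poles in $\CC^*$ lie at the $r^2$ points $w_i/z_j$. The order of the pole at $w_i/z_j$ is at most $\sum_u|u_i|+\sum_v|v_j|$. So the number of poles in $\CC^*$, counted with multiplicity, is at most $r$ times the weight.

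Let $b$ run through a homogeneous basis of $M$, and let $\nu_b$ be the degree of $b$. By~(\ref{eq:H}), for small $\zeta>0$ the $(u,v)$ entry equals
$$\zeta^{x_v-|v|}\sum_b\ \Bigl\langle m^*,\prod_iY(u_i,w_i)b\Bigr\rangle\ \zeta^{\nu_b}\ \Bigl\langle b^*,\prod_iY(v_i,z_i)m\Bigr\rangle .$$
By the Cauchy-Binet formula, each term of the determinant involves $D$ distinct vectors $b$. Hence $\ord_0\Delta\geq E_M(D)-\sigma$, where $\sigma=\sum_v(|v|-x_v)$.

For large $\zeta$ we move the $v_i$ to the left of the $u_i$. An entry vanishes unless $u$ and $v$ have the same parity, so the resulting sign depends only on the column. We get a similar expansion with $\zeta^{-\nu_b}$ in place of $\zeta^{\nu_b}$, and so $\ord_\infty\Delta\geq E_M(D)+\sigma$. The lemma follows, since the orders of a rational function add up to zero.
\end{proof}

\subsection{}
\begin{prop}{prop:dom}
Assume that $\phi_1$ dominates $X$. Then $Z_X\leq Z_M$. If $\dim M_0=1$, then also $Z_X(t)\leq e^{\gamma(M)/t}$ for all $t>0$.
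\end{prop}
\begin{proof}
\Lem{lem:count} gives $E_M\leq E_X$, and the first claim follows from \Lem{lem:major}.

Let $\dim M_0=1$. Substitute $(w_i,z_i)=(\zeta_iw,\zeta_iz)$ in $\phi_r(\otimes u_i,\otimes v_i)$, and multiply by $\prod_i\zeta_i^{|u_i|-x_{u_i}+|v_i|-x_{v_i}}$; this only rescales rows and columns. Let all $\zeta_{i+1}/\zeta_i$ tend to zero. By~(\ref{eq:H}), only the intermediate vector $m$ survives between consecutive pairs of points, so the limit is $\pm\prod_i\phi_1(u_i,v_i)$. This vanishes unless $u_i$ and $v_i$ have the same parity for all $i$, so the sign depends only on the row. Therefore, in a basis of homogeneous tensors, a minor of $\phi_r$ is non-zero whenever the same minor of $\phi_1^{\otimes r}$ is non-zero.

Fix $n$. By Gaussian elimination, $\CC(w,z)\otimes U_{\leq n}$ has two bases, both adapted to the filtration by degree, in which the matrix of $\phi_1$ has at most one non-zero entry in each row and each column. Let $\cE$ be the graded space with one basis vector, of degree $(|p|+|q|)/2$, for each non-zero entry $\phi_1(p,q)$. By multilinearity, each non-zero minor of size $D$ of the restriction of $\phi_1$ to $U_{\leq n}$ has weight at least $2E_\cE(D)$. Tensor products of the two bases show that $\phi_1^{\otimes r}$ dominates $\cE^{\otimes r}$, and hence so does $\phi_r$. By Lemmas~\ref{lem:count} and~\ref{lem:major},
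$$Z_\cE(t)^r\leq Z_M(t/r).$$
Given $D_0\leq\dim X$, for large $n$ we have $E_\cE(D)\leq E_X(D)$ for all $D\leq D_0$. Using \Lem{lem:major} again we obtain $Z_X(t)^r\leq Z_M(t/r)$.

For $\frac t{r+1}\leq t'\leq\frac tr$ this gives $t'\log Z_M(t')\geq\frac{r}{r+1}\,t\log Z_X(t)$. Letting $t'\to0$ we get $\gamma(M)\geq t\log Z_X(t)$.
\end{proof}

\subsection{}
\begin{lem}{lem:B}
The forms $B$ and $\phi_1$ dominate $V$.
\end{lem}
\begin{proof}
Given $D\leq\dim V$, choose $D$-dimensional graded subsuperspaces $P,Q$ with $V_{<n}\subset P,Q\subset V_{\leq n}$ which are non-degenerately paired by the invariant form. They are $L_1$-stable, so by~(\ref{eq:B}) they are non-degenerately paired by $B$. Lifting their bases to $U$, we get a non-zero minor of $B$ of weight $2E_V(D)$. The same minor of $\phi_1$ is non-zero, since $(w-z)^{|u|+|v|}\phi_1(u,v)\to B(u,v)$ as $w\to z$.
\end{proof}

\subsection{Proof of \Thm{thm:min}}\label{pfmin}
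By \Lem{lem:B} we can apply \Prop{prop:dom} with $X=V$. Its first claim is (i). Its second claim, for $M=V$ and $x=0$, is (ii).\qed

\subsection{Branching functions}
Let $\fa$ be a semisimple subalgebra of a simple Lie algebra $\fg$, and let $k\in\ZZ_{>0}$. For integrable highest weights $\Lambda$ of $\fhg$ of level $k$ and $\lambda$ of $\hat\fa$, let $M^\Lambda_\lambda$ be the multiplicity space of $L_{\hat\fa}(\lambda)$ in $L(\Lambda)$. It is graded by the operator $L_0$ of the coset Virasoro algebra, whose central charge we denote by $c$. By~\cite{KW2},
$$\lim_{t\to0}e^{-\frac{\pi^2c}{6t}}Z_{M^\Lambda_\lambda}(t)=b(\Lambda,\lambda):=\sum_{\Lambda',\lambda'}S_{\Lambda\Lambda'}\,\ol{\dot S_{\lambda\lambda'}}\,\dim (M^{\Lambda'}_{\lambda'})_0,$$
where $S,\dot S$ are the modular $S$-matrices of $\fhg,\hat\fa$.

\subsubsection{}
\begin{cor}{cor:KW}
If $M^\Lambda_\lambda\neq0$, then $b(\Lambda,\lambda)>0$.
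\end{cor}
\begin{proof}
For the pair of vacuum weights the multiplicity space is the coset vertex algebra $C$, and the number $b$ is positive because the vacuum rows of $S$ and $\dot S$ are positive. The algebra $C$ is of CFT type, and it is simple by unitarity. After a shift of the grading, which does not affect the limit, $M^\Lambda_\lambda$ is a positive energy $C$-module. Now apply \Thm{thm:min} (i).
\end{proof}

\section{Modules which do not descend to the simple quotient}

In this section $U$ is conformal and of CFT type, $V=U/J$, and $M$ is an irreducible positive energy $U$-module on which $J$ acts non-trivially.

\subsection{}
\begin{thm}{thm:gap}
One has $Z_M(t)/Z_V(t)\to\infty$ as $t\to0$. If $\dim M_0=1$ and $\gamma(M)<\infty$, then $e^{-\gamma(M)/t}Z_V(t)\to0$.
\end{thm}

We will show that $\phi_1$ dominates any number of copies of $V$, after a shift of degrees. The point is that the rows and the columns of a non-zero minor can be pushed into $J$ at a bounded cost per vector, which makes room for one more copy of $V$.

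\subsection{Notation}
Replacing $U$ by its quotient by the annihilator of $M$, we assume that $M$ is faithful; then $J\neq0$. Each non-zero ideal $I$ satisfies $I\cdot M=M$, so a product of non-zero ideals is non-zero. In particular, $J$ is not purely odd. Fix a non-zero even homogeneous $a\in J$.

Let $\Theta_d$ be the space of even functionals on $U$ vanishing on $U_{>d}$. For $\theta\in\Theta_d$ set
$$\phi_\theta(p,q):=\theta(Y(p,w)Y(q,z)\vac)\in\CC(w,z).$$
Note that $\phi_{\pr}(p,q)=B(p,q)(w-z)^{-|p|-|q|}$.

\subsubsection{}
\begin{lem}{lem:sep}
Let $v\in U$ be even and non-zero.
\begin{itemize}
\item[(i)] There exist $d$ and $\theta\in\Theta_d$ with $\theta(Y(a,2)Y(a,1)v)\neq0$.
\item[(ii)] There exists an even $A\in U$ with $\langle m^*,Y(A,2)Y(v,1)m\rangle\neq0$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Let $I$ be the set of $u\in U$ such that all graded components of $Y(a,2)Y(a,1)u$ vanish. For $u\in I$, the components of $Y(u',\zeta)Y(a,2)Y(a,1)u$ are rational in $\zeta$ and vanish for large $\zeta$, hence identically. The same holds with several further fields. Expanding at $0$, $1$ and $2$, we see that $I$ is an ideal, and that $Y(a_1,2)Y(a_2,1)I=0$ for all $a_1,a_2$ in the ideal $(a)$. Since $(a)$ is $L_{-1}$-stable, the points $2,1$ can be replaced by variables. Thus $(a)\cdot((a)\cdot I)=0$, and so $I=0$.

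(ii) Let $I$ be the set of $u$ with $\langle m^*,Y(A,2)Y(u,1)m\rangle=0$ for all $A\in U$. Taking iterated products for $A$, we see that all correlation functions containing $Y(u,1)$ vanish identically. Expanding them at $1$, we find that $I$ is an ideal. Expanding them at $0$ and $\infty$ and using irreducibility, we find that all matrix coefficients of $Y(u,1)$ on $M$ vanish. Since $L_{-1}I\subset I$, the ideal $I$ annihilates $M$, so $I=0$. For even $v$ only the even part of $A$ contributes.
\end{proof}

\subsubsection{}
\begin{lem}{lem:insert}
For each $d$ there exists $d'$ with the following property. Let $p_i,q_i$ be homogeneous, $\theta\in\Theta_d$, and $\det\phi_\theta(p_i,q_j)\neq0$. Then, for some $\theta'\in\Theta_{d'}$ and some even $A\in U_{\leq d'}$, the rational functions
\begin{align*}
R(y,y')&:=\det\theta'\bigl(Y(a,y)Y(a,y')Y(p_i,w)Y(q_j,z)\vac\bigr),\\
R_M(y)&:=\det\langle m^*,Y(A,y)Y(p_i,w)Y(q_j,z)m\rangle
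\end{align*}
are non-zero.
\end{lem}
\begin{proof}
Let $\Lambda$ be the space of functionals $v\mapsto\theta'(Y(a,2)Y(a,1)v)$ with $\theta'\in\Theta_{d'}$, or the space of functionals $v\mapsto\langle m^*,Y(A,2)Y(v,1)m\rangle$ with even $A\in U_{\leq d'}$. By \Lem{lem:sep} we can choose $d'$ so that, in both cases, each even functional on $U_{\leq d}$ is the restriction of an element of $\Lambda$.

Using a linear section, choose $\lambda_\veps\in\Lambda$ which agrees with $\theta\circ\veps^{-L_0}$ on $U_{\leq d}$. Then $\lambda_\veps=O(\veps^{-d})$ in the finite-dimensional space $\Lambda$. Hence
\begin{align*}
\veps^{|p|+|q|}\lambda_\veps\bigl(Y(p,\veps w)Y(q,\veps z)\vac\bigr)
&=\lambda_\veps\bigl(\veps^{L_0}Y(p,w)Y(q,z)\vac\bigr)\\
&=\phi_\theta(p,q)+O(\veps).
\end{align*}
So $\det\lambda_\veps(Y(p_i,\veps w)Y(q_j,\veps z)\vac)\neq0$ for generic $w,z$ and small $\veps$. This number is a value of $R$ in the first case and of $R_M$ in the second.
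\end{proof}

\subsubsection{}
\begin{lem}{lem:push}
For each $d$ there exist $d'$ and $C$ with the following property. Assume that $\theta\in\Theta_d$ and that $\phi_\theta$ has a non-zero minor of size $D$ and weight $W$. Then
\begin{itemize}
\item[(i)] for some $\theta'\in\Theta_{d'}$, the restriction of $\phi_{\theta'}$ to $J\times J$ has a non-zero minor of size $D$ and weight at most $W+CD$;
\item[(ii)] $\phi_1$ has a non-zero minor of size $D$ and weight at most $W+CD$.
\end{itemize}
\end{lem}
\begin{proof}
We may assume that the vectors $p_i,q_i$ of the given minor are homogeneous. Retain the notation of \Lem{lem:insert}, and work over the field $\CC(w,z)$.

(i) The function $R$ is symmetric in $y,y'$. Let $\alpha$ and $\beta$ be its orders along $y=w$ and $y=z$. Then
$$R=(y-y')^{-2|a|D}\,(y-w)^\alpha(y'-w)^\alpha\,(y-z)^\beta(y'-z)^\beta\,R_1(y,y'),$$
where $R_1$ is a polynomial and $R_1(w,y')\neq0$. Each entry of the determinant is $O(|y'|^{d'})$ as $y'\to\infty$. So the degree of $R_1$ in $y'$ is at most $C_1D-\alpha-\beta$, where $C_1=d'+2|a|$. Therefore the coefficient of $(y-w)^\alpha$ in $R$ has some order $\beta'\leq C_1D-\alpha$ at $y'=z$.

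By the operator product expansion, the coefficient of $(y-w)^\alpha(y'-z)^{\beta'}$ in $R$ is the finite sum of the minors
$$\det\phi_{\theta'}\bigl(a_{(-n_i-1)}p_i,\ a_{(-n'_j-1)}q_j\bigr),\qquad \sum_in_i=\alpha,\quad\sum_jn'_j=\beta'.$$
One of them is non-zero. Its vectors lie in $J$, and its weight is
$$W+2|a|D+\alpha+\beta'\leq W+(2|a|+C_1)D.$$

(ii) By~(\ref{eq:H}), there is $C_2$, depending only on $d'$, such that the entries of $R_M$ have poles of order at most $C_2$ at $y=0$ and $y=\infty$. The only other poles are at $w$ and $z$. So the order of $R_M$ at one of these two points, say at $w$, is some $\alpha\leq C_2D$. As above, one of the minors $\det\phi_1(A_{(-n_i-1)}p_i,q_j)$ with $\sum n_i=\alpha$ is non-zero. Its weight is at most $W+(d'+C_2)D$.
\end{proof}

\subsection{Proof of \Thm{thm:gap}}
We claim that for each $N\geq1$ there exist $d_N,C_N$ such that, for every $D\leq N\dim V$, some $\phi_\theta$ with $\theta\in\Theta_{d_N}$ has a non-zero minor of size $D$ and weight at most $2E_{V^{\oplus N}}(D)+C_ND$.

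For $N=1$ take $\theta=\pr$ and use \Lem{lem:B}. To pass from $N$ to $N+1$, write
$$E_{V^{\oplus(N+1)}}(D)=E_{V^{\oplus N}}(D')+E_V(D''),\qquad D=D'+D''.$$
Apply \Lem{lem:push} (i) to the minor of size $D'$ given by the induction hypothesis. We get a non-zero minor of some $\phi_{\theta'}$ with all vectors in $J$. Adjoin to it the rows and columns of a non-zero minor of $\phi_{\pr}$ of size $D''$ and weight $2E_V(D'')$, and replace $\theta'$ by $\theta'+\xi\pr$ with $\xi\in\CC$. The form $\phi_{\pr}$ vanishes when one of its arguments is in $J$. So the coefficient of $\xi^{D''}$ in the new minor is the product of the two old ones, and the new minor is non-zero for some $\xi$. This proves the claim.

By \Lem{lem:push} (ii), $\phi_1$ dominates $V^{\oplus N}$ with all degrees increased by a constant $C'_N$. \Prop{prop:dom} gives
$$Ne^{-C'_Nt}Z_V(t)\leq Z_M(t),$$
and also $Ne^{-C'_Nt}Z_V(t)\leq e^{\gamma(M)/t}$ if $\dim M_0=1$. Let first $t\to0$ and then $N\to\infty$.\qed

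\section{Semisimple points of the associated variety}\label{sect:Levi}

From now on $\fg$ is basic classical, $k\neq-h^\vee$ and $V=V_k(\fg)=V^k(\fg)/J$. In this section $s\in\fh$ is a non-zero element.

\subsection{Notation}\label{Levi}
Multiplying $s$ by a scalar, we assume that $0<|\operatorname{Re}\alpha(s)|<1$ for each root $\alpha$ with $\alpha(s)\neq0$. In this section $x\in\fh$ is defined by $\alpha(x)=\operatorname{Re}\alpha(s)$, and its eigenvalues are called {\em charges}. The sign of the charge gives a decomposition $\fg=\fu_-\oplus\fl\oplus\fu$, where $\fl$ is the centralizer of $s$. Define an invariant form on $\fl$ by
$$k'(a,b):=k(a,b)+\str_\fu(\ad a\,\ad b).$$
Since $s$ is central in $\fl$ and the Killing form of $\fg$ is $2h^\vee(-,-)$, we have
\begin{equation}\label{eq:k'}
k'(s,b)=(k+h^\vee)(s,b)\quad\text{for }b\in\fl.
\end{equation}
The universal affine vertex superalgebra $V^{k'}(\fl)$ is of CFT type; let $V'$ be its simple quotient. Let $\cF$ be the $\beta\gamma bc$-system on $\fu\oplus\fu^*$. The action of $\fl$ on $\cF$ is given by quadratic currents $a_\cF$, $a\in\fl$, of level $-\str_\fu(\ad a\,\ad b)$. We set
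$$\gamma_s:=\gamma(V')+\frac{\pi^2}{6}\bigl(2\dim\fu_{\ol0}+\dim\fu_{\ol1}\bigr).$$

\subsection{}
\begin{prop}{prop:Levi}
\begin{itemize}
\item[(i)] One has $Z_V(t)=O(t^{1/2}e^{\gamma_s/t})$ as $t\to0$. In particular, $\gamma(V)\leq\gamma_s$.
\item[(ii)] If $s\in X_V$, then $\gamma(V)=\gamma_s$.
\end{itemize}
\end{prop}

We need two lemmas. For Lie algebras the first one is the parabolic Wakimoto realization, see~\cite{Fr}, Chapter 6. We include a proof which covers superalgebras. Its formulas are written for even elements; the general case is obtained by the sign rule.

\subsubsection{}
\begin{lem}{lem:Wak}
There is a homomorphism $V^k(\fg)\to\cF\otimes V^{k'}(\fl)$ which preserves degree and charge, where $\fu^*\subset\cF$ has degree $0$ and $\fu\subset\cF$ has degree $1$.
\end{lem}
\begin{proof}
Let $\CO=S(\fu^*)$ be the algebra of functions on the big cell, i.e., the $x$-finite part of the $\fg$-module coinduced from the trivial $(\fu_-+\fl)$-module. Here $\fg$ acts by derivations, $\fl$ acts linearly on the coordinates $y_i$, and a basis $u_j$ of $\fu$ is an $\CO$-basis of the derivations of $\CO$.

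Let $\CO_\infty$ be the algebra of differential polynomials in the $y_i$. The non-negative modes of $\fg$ act on it. As in the construction of chiral differential operators, the induced $\fhg$-module $\cB$ of level $k$ is a vertex superalgebra, generated by $\fg$ and $\CO$ with $[a_\lambda f]=a(f)$ and $[f_\lambda f']=0$. It is graded by degree and charge with finite-dimensional components, and in each degree the charge is bounded above.

Write $\partial/\partial y_i=\sum_jf_{ij}u_j$, and set $b_i:=\sum_j(f_{ij})_{(-1)}u_j$. Then $[b_{i\,\lambda}y_j]=\delta_{ij}$. Let
$$[b_{i\,\lambda}b_j]=P_{ij}(\lambda)=\sum_n\lambda^nP_{ij,n}.$$
The elements $P_{ij,n}$ lie in $\CO_\infty+\CO_{(-1)}\fu$, and they commute with all $y_l$ by the Jacobi identity. So they lie in $\CO_\infty$. We remove them by the usual Poincar\'e lemma, cf.~\cite{GMS}. Set $c_j:=\sum_{i,n}(\partial^ny_i)P_{ij,n}$, and let $N$ be the operator of polynomial degree on $\CO_\infty$. In the Jacobi identity
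$$[b_{i\,\lambda}P_{jl}(\mu)]-[b_{j\,\mu}P_{il}(\lambda)]=[P_{ij}(\lambda)_{\lambda+\mu}b_l]$$
replace $\lambda^n$ by multiplication by $\partial^ny_i$ and sum over $i$. Using skew-symmetry we get
$$(N+2)P_{jl}(\mu)=[b_{j\,\mu}c_l]+[c_{j\,\mu}b_l].$$
Hence the fields $\beta_j:=b_j-(N+1)^{-1}c_j$ commute, and together with the $y_i$ they generate a copy of $\cF$.

The construction is $\fl$-equivariant. For $a\in\fl$, the element $a_{(1)}\beta_j\in\CO$ has positive charge, so it vanishes. Therefore the currents $a-a_\cF$ lie in the commutant $\cB'$ of $\cF$, and they have level $k'$.

The annihilation operators of $\cF$ act locally nilpotently, so $\cB=\cF\otimes\cB'$. Comparing characters, we see that $\cB'$ has the character of the vacuum module of $\fu_-+\fl$. In particular, all its charges are non-positive, and the projection onto the part of charge zero is a homomorphism. This part has the character of $V^{k'}(\fl)$. It contains the ordered monomials in the currents $a-a_\cF$, which are linearly independent by the PBW theorem for $\cB$. So it is $V^{k'}(\fl)$, and the required map is $V^k(\fg)\to\cB\to\cF\otimes V^{k'}(\fl)$.
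\end{proof}

\subsubsection{}
\begin{lem}{lem:Heis}
One has $Z_{V'}(t)=O(t^{1/2}e^{\gamma(V')/t})$ as $t\to0$.
\end{lem}
\begin{proof}
If $k'(s,s)\neq0$, let $\fa=\CC s$. Otherwise, using~(\ref{eq:k'}), choose a plane $\fa\subset\fh$ which contains $s$ and on which $k'$ is non-degenerate. The non-zero modes of $\fa$ form a Heisenberg algebra, so $V'=\pi\otimes K$, where $\pi$ is the Fock space and $K$ is the joint kernel of the positive modes. The invariant form is a product of forms on $\pi$ and $K$, so it is non-degenerate on $K$.

The commutant $\Omega$ of the current $s$ in $V'$ is of CFT type. Since $s_{(0)}=0$ on $V'$, we have $\Omega=K$ in the first case, and $\Omega=\CC[s_{(-1)},s_{(-2)},\ldots]\otimes K$ in the second. In the second case the radical of the form on $\Omega$ is $\sum_{n>0}s_{(-n)}\Omega$. So in both cases $K$ is isomorphic, as a graded space, to the simple quotient of $\Omega$. By \Thm{thm:min} (ii), $Z_K(t)\leq e^{\gamma(K)/t}$. It remains to apply~(\ref{eq:prod}) with $a=1$ to $Z_\pi$.
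\end{proof}

\subsection{Proof of \Prop{prop:Levi} (i)}
By \Lem{lem:Wak}, $M=\cF\otimes V'$ is a positive energy $V^k(\fg)$-module with $H=L_0-x$. Each root vector of $\fu$, of charge $a\in(0,1)$, contributes to $\cF$ free generators of degrees $n+a$ and $n+1-a$, where $n\geq0$. In~(\ref{eq:prod}) the powers of $t$ for $a$ and $1-a$ cancel. So \Lem{lem:Heis} gives $Z_M(t)=O(t^{1/2}e^{\gamma_s/t})$, and (i) follows from \Thm{thm:min} (i).\qed

\subsection{Proof of \Prop{prop:Levi} (ii)}
For $a\in\fg$ set $\tilde a_{n}:=a_{(n)}-(s,a)\delta_{n,-1}$. Then
$$[\tilde a_n,\tilde b_{n'}]=\widetilde{[a,b]}_{n+n'}+(s,[a,b])\,\delta_{n+n',-1}+nk(a,b)\,\delta_{n+n',0}.$$
Give $\tilde a_n$ the {\em order} $-n$ if $a\in\fl$, and the order $-n-\frac12$ if $a\in\fu_-+\fu$. Scalars have order zero. The order of each non-zero term on the right is at least the sum of the orders on the left. If $a\in\fl$ there is equality for all of them. If $a,b\in\fu_-+\fu$, there is equality only for the middle term, and the form $(s,[a,b])$ identifies $\fu_-$ with $\fu^*$.

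Let $F^\nu\subset V^k(\fg)$ be spanned by the PBW monomials in the $\tilde a_{-n}$, $n\geq1$, of order at least $\nu$. By the above, $\gr_FV^k(\fg)$ is the vacuum module over the semidirect product of $\hat\fl$ and the modes of $\cF$. Subtracting $a_\cF$ from each $a\in\fl$, we identify it with $\cF\otimes V^{k'}(\fl)$, where now all generators of $\cF$ have degree $\frac12$.

The subspace $F^{1/2}$ is the kernel of the map $V^k(\fg)\to S(\fg)\to\CC$ given by evaluation at $s$. Since $s\in X_V$, it contains $J$. Thus $\gr_FJ$ is a graded submodule which does not contain $\vac$. Its image in the graded simple module $\cF\otimes V'$ is therefore zero.

Filter $\cF\otimes V'$ by the number of factors $\tilde a_{-n}$, and let $\Sigma$ be the set of standard monomials of the associated graded algebra. It gives a basis of $\cF\otimes V'$. If $\Sigma$ is graded by order, then $\gamma(\Sigma)=\gamma_s$ by~(\ref{eq:prod}). By \Lem{lem:regrade}, the same holds for the degree function $\deg\tilde a_{-n}=n$.

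The monomials of $\Sigma$ are linearly independent in $V$, because the lowest order part of a relation would be a relation in $\cF\otimes V'$. A monomial of degree $n$ lies in $V_{\leq n}$. Hence $E_V\leq E_\Sigma$, and $\gamma(V)\geq\gamma_s$ by \Lem{lem:major}.\qed

\section{Modular invariance}

In this section we prove \Thm{thm:modular}.

\subsection{(c) implies (a)}
If $V$ is not quasi-lisse, then by~(\ref{eq:ql}) $X_V$ contains a non-zero $s\in\fh$. \Prop{prop:Levi} gives $e^{-\gamma(V)/t}Z_V(t)=O(t^{1/2})$, so (c) fails. This also proves the last assertion of the theorem.

\subsection{(a) implies (b)}
This is the argument of~\cite{AK}; we recall it with the changes needed for odd currents. Let $S(v)=\tr_Vo(v)q^{L_0-c/24}$, where $c$ is the central charge, $o(v)$ is the degree preserving mode of $v$, and $q=e^{2\pi i\tau}$. Equip $V$ with Zhu's second vertex superalgebra structure, which is isomorphic to the original one. Its modes are denoted by $a[n]$ and its graded components by $V_{[n]}$.

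Let $\cM$ be the ring of holomorphic modular forms for $\Gamma(2)$. Let $\cS$ be the graded $\cM$-module generated by the series $S(v)$, $v\in V_{[n]}$, placed in weight $n$. Zhu's recursion formulas (\cite{Z}; \cite{DZ}, \cite{MTZ} for superalgebras) show that $\cS$ is stable under the Serre derivative. They also show that $S(v)\in\cM_{>0}\cS$ if $v$ lies in
$$\sum_{n\geq2}\fg[-n]V+\fg_{\ol1}[-1]V+\fg_{\ol0}[0]V.$$
The quotient of $V$ by this subspace is $(S(\fg_{\ol0})/I)^{\fg_{\ol0}}$, where $I$ is an ideal with zero set $X_V$. If $X_V$ is nilpotent, this quotient is finite-dimensional.

Thus $\cS$ is finitely generated over the Noetherian ring $\cM$. Hence $\chi=S(\vac)$ satisfies a monic modular linear differential equation for $\Gamma(2)$. Its solutions form a finite-dimensional $\Gamma(2)$-invariant space, which gives (b).

\subsection{(b) implies (c)}
Let $f(\tau)=\chi(-1/\tau)$. The functions $f(\tau+n)$, $n\in\ZZ$, span a finite-dimensional space. Using the Jordan form of the translation, we write $f$ as a finite sum
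$$f(\tau)=\sum_{b,j}\tau^je^{2\pi ib\tau}f_{b,j}(q),\qquad b\in\CC,\ j\in\ZZ_{\geq0}.$$
Here the $f_{b,j}$ are holomorphic in the punctured disc, and each of them is a finite combination of the functions $f(\tau+n)$ with exponential polynomials as coefficients.

Comparison with $V^k(\fg)$ gives $Z_V(t)\leq e^{C/t}$. So each $f(\tau+n)$ grows at most exponentially as $\operatorname{Im}\tau\to\infty$ in a vertical strip. Hence the $f_{b,j}$ are meromorphic at $q=0$, and
$$f(iy)=y^je^{\nu y}\bigl(T(y)+o(1)\bigr)\quad\text{as }y\to\infty,$$
where $j\geq0$, $\nu$ is real, and $T$ is a non-zero linear combination of functions $e^{i\omega y}$ with real $\omega$. Such a function is bounded and does not tend to zero. For $t=2\pi/y$ we have $f(iy)\sim Z_V(t)$. Since $t\log Z_V(t)\to\gamma(V)$ by \Thm{thm:min}, we get $2\pi\nu=\gamma(V)$, and (c) follows.\qed

\subsection{}
\begin{cor}{cor:Levi}
The vertex superalgebra $V_k(\fg)$ is quasi-lisse if and only if $\gamma(V)<\gamma_s$ for all non-zero $s\in\fh$.
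\end{cor}
\begin{proof}
If $\gamma(V)=\gamma_s$ for some $s$, then (c) fails by \Prop{prop:Levi} (i). The converse follows from~(\ref{eq:ql}) and \Prop{prop:Levi} (ii).
\end{proof}

\section{$V_k(\fg)$-modules}

In this section $L$ and $x$ are as in \S\ref{xgrading}, and $T\subset L$ is the lowest eigenspace of $L_0$. Filter $V$ by the number of factors $a_{(-n)}$, where $a\in\fg$ and $n\geq1$. Let $\Sigma$ be the set of standard monomials of $\gr V$, formed with a weight basis of $\fg$. The following fact is well known, cf.~\cite{Li3}.

\subsection{}
\begin{lem}{lem:span}
If $L$ is a $V$-module, then $L$ is spanned by $\Sigma\cdot T$.
\end{lem}
\begin{proof}
Filter $L$ by the number of factors $a_{(-n)}$ applied to $T$. Then $\gr L$ is a module over the supercommutative algebra $\gr V^k(\fg)$, generated by $T$. Let $v\in J$ have symbol $\bar v$, and let $u\in T$. The non-negative modes of $\fg$ preserve $T$. So the formula for normally ordered products gives $0=v_{(-1)}u\equiv\bar vu$ modulo terms with fewer factors. Thus $\gr L$ is a $\gr V$-module.
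\end{proof}

\subsection{Proof of \Thm{thm:arak}}
By \Thm{thm:min} (i), $\gamma(L)\geq\gamma(V)$. Let $L$ be a $V$-module. The space $T$ is a quotient of $U(\fn_-)$, where $\fn_-\subset\fg$ is the negative nilpotent subalgebra, so $Z_T(t)$ grows at most as a power of $1/t$. By \Lem{lem:span}, $\gamma(L)\leq\gamma(\Sigma)$, where $\Sigma$ is graded by $L_0-x$. By \Lem{lem:regrade}, $\gamma(\Sigma)=\gamma(V)$. This proves (i).

If $L$ is not a $V$-module and $\gamma(L)=\gamma(V)$, then \Thm{thm:gap} gives $e^{-\gamma(V)/t}Z_V(t)\to0$. This contradicts condition (c) of \Thm{thm:modular}, and so (ii) holds.

Finally, let $L$ be ordinary and $x=0$. If $L$ is a $V$-module, then $Z_L\leq\dim T\cdot Z_V$ by \Lem{lem:span}. Otherwise $Z_L/Z_V\to\infty$ by \Thm{thm:gap}. This proves (iii).\qed

\section{Example: $\fsl(m|n)$}

In this section $\fg=\fsl(m|n)$ with $m>n\geq1$. We use the supertrace form, so $(\veps_i,\veps_i)=1$, $(\delta_j,\delta_j)=-1$ and $h^\vee=m-n$. Set $\kappa:=k+h^\vee\neq0$.

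\subsection{}
\begin{prop}{prop:slmn}
The conditions of \Thm{thm:modular} hold if and only if $k$ is boundary admissible, i.e., $\kappa=\frac{m-n}{u}$, where $u$ is a positive integer coprime to $m-n$.
\end{prop}
\begin{proof}
At a boundary admissible level, the character formula of~\cite{GK1} (see~\cite{GK2}, Section 10) gives
$$Z_V(t)=\prod_{j\geq1,\ u\nmid j}(1+e^{-jt})^{\dim\fg_{\ol1}}(1-e^{-jt})^{-\dim\fg_{\ol0}},$$
and (c) follows from~(\ref{eq:prod}).

Conversely, let $V$ be quasi-lisse. Its Zhu algebra is a finitely generated $U(\fg_{\ol0})$-module with associated variety inside $X_V$. So the center of $U(\fg_{\ol0})$ has finite-dimensional image in it, and $V$ has finitely many irreducible highest weight modules.

Take the distinguished base of $\fhg$. Let $\sigma$ be the spectral flow which fixes the even roots and sends $\veps_i-\delta_j$ to $\veps_i-\delta_j-\delta$. Twisting by $\sigma$ preserves the class of $V$-modules~\cite{Li2}. The image of the base under $\sigma^N$ is obtained by the odd reflexions in the roots
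$$\beta=l\delta-\veps_i+\delta_j,\qquad l=1,\ldots,N,\quad j=n,\ldots,1,\quad i=1,\ldots,m,$$
where $i$ varies fastest and $l$ slowest. So $\sigma$ permutes the irreducible highest weight $V$-modules, and $\sigma^N$ fixes $V$ for some $N>0$.

Under the odd reflexion in $\beta$, the $\rho$-shifted highest weight $\mu$ of $V$ becomes $\mu+\beta$ if $(\mu,\beta)=0$, and is unchanged otherwise (\cite{GK2}, Section 2). Call $\beta$ {\em effective} in the first case. Write $(\mu,\veps_i-\delta_j)=a_i-b_j$, starting with $a_i=m-i$ and $b_j=j-1$. Then $\beta$ is effective exactly when $a_i=b_j+l\kappa$, and in this case both $a_i$ and $b_j$ drop by $1$.

Since $\sigma^N$ fixes $V$, all $a_i$ drop in total by the same number $A$, and all $b_j$ by the same number $B$, where $B-A=N\kappa$. Counting the effective roots gives $mA=nB$. Hence $A,B>0$ and $\kappa=\frac pu$ with coprime positive integers $p,u$. Only the roots with $u|l$ can be effective.

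If $p>m-n$, then $b_n+l\kappa>m-1\geq a_i$ for all such $l$, so $B=0$, a contradiction. If $p<m-n$, set $i_0=m-n-p+1\geq2$. For $l=u$ the effective roots are exactly those with $i\geq i_0$. They lower each $a_i$ with $i\geq i_0$ by $n$, and each $b_j$ by $n+p$. So the same pattern repeats for $l=2u,3u,\ldots$, and $a_1$ never drops. Thus $A=0$, a contradiction. Therefore $p=m-n$.
\end{proof}

\begin{thebibliography}{MMM}

\bibitem[ADS]{ADS} D.~Adamovi\'c, X.~Dai, K.~Sun, {\em Classification of quasi-lisse simple affine vertex algebras}, arXiv:2611.12723.

\bibitem[AM]{AM} D.~Adamovi\'c, A.~Milas, {\em Vertex operator algebras associated to modular invariant representations for $A_1^{(1)}$}, Math. Res. Lett. 2 (1995).

\bibitem[A1]{A1} T.~Arakawa, {\em Associated varieties of modules over Kac-Moody algebras and $C_2$-cofiniteness of $W$-algebras}, Int. Math. Res. Not. (2015).

\bibitem[A2]{A2} T.~Arakawa, {\em Rationality of admissible affine vertex algebras in the category $\CO$}, Duke Math. J. 165 (2016).

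\bibitem[AEL]{AEL} T.~Arakawa, J.~van Ekeren, H.~Li, {\em Modular invariance of characters of quasi-lisse vertex algebras}, arXiv:2605.29921.

\bibitem[AK]{AK} T.~Arakawa, K.~Kawasetsu, {\em Quasi-lisse vertex algebras and modular linear differential equations}, Progr. Math. 326 (2018).

\bibitem[BMR]{BMR} C.~Beem, C.~Meneghelli, L.~Rastelli, {\em Free field realizations from the Higgs branch}, J. High Energy Phys. (2019).

\bibitem[BK]{BK} W.~Borho, H.~Kraft, {\em \"Uber die Gelfand-Kirillov-Dimension}, Math. Ann. 220 (1976).

\bibitem[DJX]{DJX} C.~Dong, X.~Jiao, F.~Xu, {\em Quantum dimensions and quantum Galois theory}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem[DZ]{DZ} C.~Dong, Z.~Zhao, {\em Modularity in orbifold theory for vertex operator superalgebras}, Comm. Math. Phys. 260 (2005).

\bibitem[Fe]{Fe} R.~Fedorov, {\em Irregular Wakimoto modules and the Casimir connection}, Selecta Math. 16 (2010).

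\bibitem[Fr]{Fr} E.~Frenkel, {\em Langlands correspondence for loop groups}, Cambridge University Press, 2007.

\bibitem[FHL]{FHL} I.~Frenkel, Y.-Z.~Huang, J.~Lepowsky, {\em On axiomatic approaches to vertex operator algebras and modules}, Mem. Amer. Math. Soc. 104 (1993).

\bibitem[GMS]{GMS} V.~Gorbounov, F.~Malikov, V.~Schechtman, {\em Gerbes of chiral differential operators. II}, Invent. Math. 155 (2004).

\bibitem[GK1]{GK1} M.~Gorelik, V.~G.~Kac, {\em Characters of (relatively) integrable modules over affine Lie superalgebras}, Jpn. J. Math. 10 (2015).

\bibitem[GK2]{GK2} M.~Gorelik, V.~G.~Kac, {\em (Quasi-)admissible modules over symmetrizable Kac-Moody superalgebras}, arXiv:2512.00460.

\bibitem[GS]{GS} M.~Gorelik, V.~Serganova, {\em Snowflake modules and Enright functor for Kac-Moody superalgebras}, Algebra Number Theory 16 (2022).

\bibitem[KW1]{KW1} V.~G.~Kac, M.~Wakimoto, {\em Modular invariant representations of infinite-dimensional Lie algebras and superalgebras}, Proc. Nat. Acad. Sci. USA 85 (1988).

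\bibitem[KW2]{KW2} V.~G.~Kac, M.~Wakimoto, {\em Modular and conformal invariance constraints in representation theory of affine algebras}, Adv. Math. 70 (1988).

\bibitem[KW3]{KW3} V.~G.~Kac, M.~Wakimoto, {\em Integrable highest weight modules over affine superalgebras and Appell's function}, Comm. Math. Phys. 215 (2001).

\bibitem[Li1]{Li1} H.-S.~Li, {\em Symmetric invariant bilinear forms on vertex operator algebras}, J. Pure Appl. Algebra 96 (1994).

\bibitem[Li2]{Li2} H.-S.~Li, {\em The physics superselection principle in vertex operator algebra theory}, J. Algebra 196 (1997).

\bibitem[Li3]{Li3} H.-S.~Li, {\em Abelianizing vertex algebras}, Comm. Math. Phys. 259 (2005).

\bibitem[MTZ]{MTZ} G.~Mason, M.~Tuite, A.~Zuevsky, {\em Torus $n$-point functions for $\mathbb R$-graded vertex operator superalgebras and continuous fermion orbifolds}, Comm. Math. Phys. 283 (2008).

\bibitem[MMS]{MMS} S.~Mathur, S.~Mukhi, A.~Sen, {\em On the classification of rational conformal field theories}, Phys. Lett. B 213 (1988).

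\bibitem[SYZ]{SYZ} P.~Shan, W.~Yan, Q.~Zhao, {\em Associated varieties of simple affine vertex algebras at rational levels}, arXiv:2606.08990.

\bibitem[X]{X} F.~Xu, {\em On a conjecture of Kac-Wakimoto}, Publ. Res. Inst. Math. Sci. 37 (2001).

\bibitem[Z]{Z} Y.~Zhu, {\em Modular invariance of characters of vertex operator algebras}, J. Amer. Math. Soc. 9 (1996).

\end{thebibliography}

\end{document}
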